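\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ev}{ev}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cO{{\mathcal O}}
\def\cX{{\mathcal X}}
\def\M{{\mathfrak M}}
\def\Mb{\overline M}
\def\bR{{\mathbf R}}
\def\bZ{{\mathbf Z}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Elliptic curves and area minimizing tori in K3 surfaces]
{The number of elliptic curves and of area minimizing tori in K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On an arbitrary complex projective $K3$ surface, we bound the difference between the genus one Gromov-Witten invariant of a primitive ample class and the actual number of integral curves. Nothing is assumed about the singularities of rational curves. It follows that, for every Ricci-flat metric on a $K3$ surface, the number of primitive calibrated tori of area at most $A$ through a very general point is asymptotic to $Te^T/48\pi^2\zeta(22)$, where $T=2\pi A/\sqrt{\vol}$.
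\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a complex $K3$ surface and let $\beta\in\Pic X$ be a primitive effective class. We write $S_g(X,\beta)$ for the number of integral curves in $|\beta|$ of geometric genus $g$ through $g$ general points, each curve counted once. Define integers $a_g(n)$ by
\[
\sum_n a_g(n)q^n=\Big(\sum_{k>0}k\sigma_1(k)q^k\Big)^g\cdot\frac1q\prod_{k>0}\frac1{(1-q^k)^{24}}.
\]
If $(X,\beta)$ is a very general polarized surface, then $S_g(X,\beta)=a_g(\frac12\beta^2)$. For $g=0$ this is the formula of Yau and Zaslow \cite{YZ}, established by Beauville \cite{B} and Chen \cite{C}. For $g>0$ it is due to Bryan and Leung \cite{BL}.

When $|\beta|$ has reducible members, counting curves and computing Gromov-Witten invariants become different problems. Wu \cite{W} solved both in genus zero for twice the polarization of a general surface, using that the rational curves of smaller degree are nodal and meet transversely. Much more is now known about the invariants (\cite{KMPS}, \cite{PT}, \cite{OP}). In particular, let $N_g(\gamma)$ be the reduced genus $g$ invariant of an effective class $\gamma$ with $g$ point conditions. By \cite{KMPS} for $g=0$ and by \cite{PY} for $g=1$,
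\begin{equation}\label{mcf}
N_g(\gamma)=\sum_{j\mid\gamma}j^{4g-3}a_g\big(\gamma^2/2j^2\big),\qquad g=0,1.
\end{equation}
For actual curves on an arbitrary surface there are existence theorems (\cite{CGL}, \cite{CG}). Counting them is harder, because the singularities of the rational curves are unknown, and so are the contributions of their multiple covers. Our first result bounds these contributions without knowing the singularities.

\begin{thm}\label{thmA}
Let $X$ be any complex projective K3 surface and $\beta$ a primitive ample class. Let $m$ be the least degree $\beta\cdot C$ of a curve $C\subset X$. Then
\begin{equation}\label{main}
0\le N_1(\beta)-S_1(X,\beta)\le\frac1{m^2}\sum_{\gamma+\gamma'=\beta}(\beta\cdot\gamma)^2(\gamma\cdot\gamma')N_0(\gamma)N_1(\gamma'),
\end{equation}
where $\gamma,\gamma'$ run over nonzero effective classes. There is an absolute constant $C_0$ such that
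\begin{equation}\label{unif}
1-C_0\frac{(\beta^2)^{3/2}\log\beta^2}{m^2}\le\frac{S_1(X,\beta)}{a_1(\frac12\beta^2)}\le1.
\end{equation}
\end{thm}

We apply this to a problem in which special surfaces cannot be avoided. Let $Y$ be the $K3$ manifold with a Ricci-flat metric. The metric is K\"ahler for a $2$-sphere of complex structures \cite{Hi}, the twistor sphere. A \emph{calibrated surface of genus $g$} is an integral curve of geometric genus $g$ for one of these complex structures, with its orientation. It minimizes area in its homology class. Conversely, in a class of square at least $-2$, every area minimizing cycle is holomorphic for one of them. Let $n_g(A)$ be the number of calibrated surfaces of genus $g$ that have primitive homology class, have area at most $A$, and pass through $g$ given points. Put
\[
T=\frac{2\pi A}{\sqrt{\vol(Y)}}.
\]

\begin{thm}\label{thmB}
For every Ricci-flat metric on $Y$, and every point outside a countable union of surfaces in $Y$,
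\[
n_1(A)\sim\frac{T\,e^T}{48\pi^2\zeta(22)}\qquad(A\to\infty).
\]
The complex structures for which these tori are holomorphic become equidistributed on the twistor sphere.
\end{thm}

So, as in the prime geodesic theorem for hyperbolic surfaces, neither the exponent nor the constant depends on the moduli of the metric. For generic metrics Theorem \ref{thmA} is not needed, and a simpler argument covers every genus.

\begin{thm}\label{thmC}
For almost every Ricci-flat metric, every $g\ge0$ and almost every choice of the $g$ points, $n_g(A)\sim\Phi_g(T)$, where
\[
\Phi_g(T)=\frac{32\pi^2}{\zeta(22)}\Big(\frac{T^3}{1536\pi^4}\Big)^g\frac{e^T}{T^2}.
\]
For every metric, $n_g(A)\le(1+o(1))\Phi_g(T)$.
\end{thm}

The closest earlier work that we know is by Filip \cite{F}. He counted special Lagrangian fibrations in a generic twistor family, that is, calibrated tori of self-intersection zero. Their number grows like $A^{20}$. Kachru, Tripathy and Zimet \cite{KTZ} revisited this count and allowed nongeneric families. Theorem \ref{thmB} counts tori of all self-intersections.

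The proof has three steps.

1) We deform $X$ so that all curves in $|\beta|$ become integral. The difference $N_1(\beta)-S_1(X,\beta)$ is the number of curves on the nearby surface whose limit on $X$ acquires rational tails. We give each such curve a weight, made from the thicknesses of the nodes of its limit and the degrees of its tails. In section 2 we show that each weight is at least $m^2$. The tool is an infinitesimal form of Mumford's argument \cite{Mu} with the holomorphic $2$-form.

2) In section 3 we show that the total weight is exactly the sum in (\ref{main}). The weight is the intersection with a boundary divisor, whose coefficients are those in Hain's formula \cite{Ha} for the theta divisor. With this choice the excess components made of multiple covers contribute nothing. The boundary is evaluated along Noether-Lefschetz loci, as in \cite{MP} and \cite{PY}.

3) In sections 4 and 5 we sum over $H^2(Y,\bZ)$, and show that the error (\ref{main}) is negligible on average for every metric.

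The results stop short of the following. We do not obtain the asymptotics of spheres for every metric, which would require control of singular rational curves on special surfaces. We also do not treat imprimitive classes, or special metrics in genus $g\ge2$.

\section{Decomposition of the moduli space $\M$}

Let $X$ be projective and $\beta$ primitive and ample. In sections 1--3 degrees are taken with respect to $\beta$, and only curves of degree at most $\beta^2$ are considered. Since $X$ is not uniruled, finitely many of these are rational.

\begin{lem}\label{general}
A general point $x\in X$ lies on no rational curve, and on finitely many integral curves of geometric genus one. Each of the latter is smooth at $x$, its normalization $\nu$ is an immersion into $X$, and $\nu^*Q$ is a reduced divisor for every rational curve $Q$.
\end{lem}

\begin{proof}
Let $\cE\to V$ be a smooth family of normalizations of genus one curves, moving over a smooth curve $V$. The map $\nu:\cE\to X$ is dominant, so the pullback of the $2$-form of $X$ is a nonzero section of $K_\cE$. This bundle is trivial on the fibres. Hence $\nu$ is \'etale along all but finitely many fibres.

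A general member is therefore immersed with trivial normal bundle, and all families of genus one curves have dimension at most one. Moreover $\nu^*Q$ is reduced where $\nu$ is \'etale, so it meets a general fibre transversely. Thus only finitely many genus one curves fail the assertions about $\nu$. Remove from $X$ these curves, the rational curves, and the locus swept out by the singular points of genus one curves, which has dimension at most one.
\end{proof}

Fix such a point $x$, and let $\M_0=\ev^{-1}(x)\subset\Mb_{1,1}(X,\beta)$.

\begin{lem}\label{core}
Let $f:(C,p)\to X$ be a point of $\M_0$.

1) $C$ is the union of a smooth genus one curve $E$ containing $p$ and of trees of rational curves. The restriction $f|_E$ is an \'etale cover followed by one of the maps $\nu$.

2) There are finitely many possibilities for $(E,p,f|_E)$ and for the points at which the trees are attached.

3) Exactly $S_1(X,\beta)$ points of $\M_0$ have no trees. They are isolated and reduced, and have no automorphisms.
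\end{lem}

\begin{proof}
Some noncontracted component $E$ passes through $x$. Its image is not rational, so $E$ is smooth of genus one and is \'etale over the normalization of its image. The rest of $C$ consists of trees. By stability no tree is entirely contracted. Each tree therefore maps into the union of the rational curves and cannot contain $p$. This proves 1) and 2).

If there are no trees, then $f$ is birational onto its image because $\beta$ is primitive. The tangent space of $\M_0$ at $f$ is $H^0(N_f(-p))=H^0(\cO_E(-p))=0$.
\end{proof}

Next we deform $X$. Let $\Gamma$ be the finite set of classes $\gamma$ such that $\gamma$ and $\beta-\gamma$ are nonzero and effective. These two classes are linearly independent, since $\beta$ is primitive. Let $\cX\to B$ be the restriction of the Kuranishi family to a smooth two dimensional germ with general tangent plane. Write $B_\gamma\subset B$ for the locus where $\gamma$ stays of type $(1,1)$, and put $\Delta=B_\beta$. These loci are smooth curves. For $\gamma\in\Gamma$, the curves $B_\gamma$ and $B_{\beta-\gamma}$ meet transversely, and only at $0$. Let $t$ be a coordinate on $\Delta$. For small $t\ne0$ every member of $|\beta|$ on $X_t$ is integral, since a decomposition would specialize to one on $X$.

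Extend $x$ to a section of $\cX\to B$. The curves that Lemma \ref{general} removes from the generic fibre over $\Delta$ specialize to curves in $X$. Taking $x$ outside these, we may assume that $x(t)$ satisfies the lemma for all small $t$. Let $\M$ be the space of one-pointed genus one stable maps to fibres of $\cX\to B$, of class $\beta$, sending the marked point to this section. It is proper over $B$ and is supported over $\Delta$.

We use the ordinary virtual classes of the K\"ahler family $\cX\to B$, represented by analytic cycles with rational coefficients. We need their splitting and divisor axioms, and the following description of the reduced class (\cite{MP}, \cite{KT}).

\smallskip
(R) \emph{Over a small disc transverse to $B_\gamma$, the ordinary virtual class of stable maps of class $\gamma$ is the reduced virtual class of the one fibre in which $\gamma$ has type $(1,1)$.}
\smallskip

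The virtual dimension of $\M$ is one. By (R) and Lemma \ref{core}, the fibre over $t\ne0$ consists of $N_1(\beta)$ reduced points. Call the components of $\M$ that dominate $\Delta$ \emph{branches}, and let $e_b$ be the degree of a branch $b$ over $\Delta$. After shrinking $B$, each branch meets $\M_0$ in one point. We have
\begin{equation}\label{vir}
[\M]^{vir}=\sum_b[b]+Z,
\end{equation}
where $Z$ is a $1$-cycle on $\M_0$. The points in Lemma \ref{core}, 3) are reduced in $\M_0$, and $\M$ has dimension at least one there. So each lies on a single branch, of degree one. Call the remaining branches \emph{degenerate}. Then
\begin{equation}\label{diff}
N_1(\beta)-S_1(X,\beta)=\sum_{b\text{ degenerate}}e_b.
\end{equation}

After a base change $t=\tau^e$, a branch $b$ gives a family of stable maps over the $\tau$-disc. Resolve its total space minimally, and write the result as $f:\cC\to\cX$. The surface $\cC$ is smooth. Its central fibre $C$ is reduced and nodal, and again consists of $E$ and trees. For a node $n$ of $C$, let $d_n$ be the degree of the part of $C$ that $n$ separates from $E$. Define the \emph{weight}
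\[
w(b)=\frac1e\sum_nd_n^2.
\]
A node $z_1z_2=\tau^\ell$ of the stable family gives $\ell$ nodes of $C$ with the same $d_n$, so $w(b)$ does not depend on $e$. It is zero if $b$ is not degenerate.

The following two propositions are proved in sections 2 and 3.

\begin{prop}\label{lower}
If $b$ is degenerate, then $w(b)\ge m^2$.
\end{prop}

\begin{prop}\label{total}
$\displaystyle\sum_be_bw(b)=\sum_{\gamma+\gamma'=\beta}(\beta\cdot\gamma)^2(\gamma\cdot\gamma')N_0(\gamma)N_1(\gamma')$.
\end{prop}

Together with (\ref{diff}), they give the inequality (\ref{main}).

We close this section with a known statement in arbitrary genus.

\begin{lem}\label{upper}
For any K3 surface $X$ and any primitive class $\beta$, we have $S_g(X,\beta)\le a_g(\frac12\beta^2)$. Equality holds if $(X,\beta)$ is a very general polarized surface.
\end{lem}

\begin{proof}
The equality for $g=0$ is \cite{B} and \cite{C}. Let $g>0$ and $\Pic X=\bZ\beta$. Curves of geometric genus $h$ move in dimension at most $h$, and for $h>0$ the general member of a family of dimension $h$ is immersed (see \cite{DS}). So a genus $g$ stable map through $g$ general points is the normalization $C$ of an immersed curve. It is a reduced point of the moduli space, because $H^0(K_C(-p_1-\dots-p_g))=0$. The equality then follows from \cite{BL}.

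For any $X$ with $\beta^2>0$, the curves counted by $S_g$ give isolated points in a space of stable maps of reduced virtual dimension zero. They deform to distinct points on a nearby very general pair, which gives the inequality. If $\beta^2\le0$, an integral curve of class $\beta$ is a $(-2)$-curve or a fibre of an elliptic fibration. The inequality then follows from $a_0(-1)=a_1(0)=1$ and $a_0(0)=24$.
\end{proof}

\section{Proof of Proposition \ref{lower}}

Let $f:\cC\to\cX$ be the family attached to a degenerate branch, and let $p\subset\cC$ be the marked section. Choose a node $q$ of $C$ that lies on $E$. Since $f|_E$ is an immersion, there are coordinates $(u,v,t)$ on $\cX|_\Delta$, centred at $f(q)$, such that $f$ maps the germ $(E,q)$ isomorphically onto $v=t=0$. We also write $u,v$ for the pullbacks of these functions to $\cC$.

\begin{lem}\label{order}
The function $v$ vanishes to order at least $e$ along $E$ near $q$.
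\end{lem}

\begin{proof}
We may assume $e>1$. Let $\cC_j\subset\cC$ be the subscheme $\tau^j=0$. As $t=\tau^e$, the map $f$ sends $\cC_e$ into $X$. Pull back the $2$-form $\omega$ of $X$ to $\cC_e$, and apply the natural map
\[
\Omega^2_{\cC_e}=\Omega^2_\cC\big/\big(\tau^e\Omega^2_\cC+\tau^{e-1}d\tau\wedge\Omega^1_\cC\big)\longrightarrow K_\cC|_{\cC_{e-1}}.
\]
We get a section $s\in H^0(\cC_{e-1},K_\cC)$.

Near $x$, choose fibre coordinates on $\cX$ that vanish on the section $x(t)$. Their pullbacks are both divisible by a local equation of $p$, and hence so is the wedge product of their differentials. Therefore $s\in H^0(\cC_{e-1},K_\cC(-p))$. The powers of $\tau$ filter this sheaf with quotients $\omega_C(-p)$. The space $H^0(\omega_C)$ is spanned by the nowhere vanishing $1$-form on $E$, so $H^0(\omega_C(-p))=0$. It follows that $s=0$.

At a point of $E\setminus\{q\}$ close to $q$, the functions $u,\tau$ are local coordinates on $\cC$. There $s$ is a unit times
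\[
du\wedge dv=\frac{\partial v}{\partial\tau}\,du\wedge d\tau.
\]
So $\tau^{e-1}$ divides $\partial v/\partial\tau$. Since $v$ vanishes for $\tau=0$, it is divisible by $\tau^e$.
\end{proof}

Let $K$ be the connected component of $C\cap f^{-1}(f(q))$ containing $q$. It is either the point $q$ or a tree of contracted components, and $v$ is holomorphic on a connected neighbourhood of it. Besides $E$, the noncontracted components meeting $K$ are rational curves $G_1,\dots,G_l$ with $l\ge1$. Each of them meets $K$ in one point, a node.

By Lemma \ref{general}, the branch $v=0$ has intersection multiplicity one with $f(G_i)$ at $f(q)$. So $f(G_i)$ is smooth there, with local parameter $v$. The order $j_i$ of $v|_{G_i}$ at the node is then at most the degree of $G_i\to f(G_i)$. Hence
\begin{equation}\label{sheets}
m\,j_i\le\beta\cdot f_*G_i.
\end{equation}

For a component $G$ meeting $K$, let $a(G)$ be the order of $v$ along $G$. Then $a(G_i)=0$ and $a(E)\ge e$. If a node $n\in K$ joins $G'$ and $G''$, with $G'$ on the side of $E$, put $\sigma_n=a(G')-a(G'')$. We claim that
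\begin{equation}\label{slope}
m\,\sigma_n\le d_n.
\end{equation}
We argue by induction, beginning with the nodes farthest from $E$.

Case 1. $G''=G_i$. The function $v$ is divisible by the $a(G')$-th power of an equation of $G'$. So $\sigma_n=a(G')\le j_i$, and (\ref{sheets}) gives the claim.

Case 2. $G''\subset K$. The divisor of $v/\tau^{a(G'')}$ has degree zero on the compact curve $G''$. It does not contain $G''$, and its horizontal part is effective. Thus $\sigma_n\le\sum\sigma_{n'}$, where $n'$ runs over the other nodes on $G''$. Since $G''$ is contracted, $d_n=\sum d_{n'}$, and the claim follows from the induction hypothesis.

Now add (\ref{slope}) over the nodes on the path from $E$ to $G_1$. All these nodes have $d_n\ge m$. Therefore
\[
e\le a(E)=\sum\sigma_n\le\sum\frac{d_n}m\le\sum\frac{d_n^2}{m^2}\le\frac{e\,w(b)}{m^2}.
\]
This proves the proposition.

\section{Calculation of the total weight}

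Consider the smooth Artin stack of one-pointed prestable genus one curves of compact type, with components labelled by effective classes. For $\gamma\in\Gamma$ it has a boundary divisor $D_\gamma$, where a node splits off an unmarked genus zero part of class $\gamma$. We pull $D_\gamma$ back to $\M$ as a line bundle with a section. Its zero locus lies in the compact fibre $\M_0$, so it has a well defined intersection number with every $1$-cycle on $\M$. Put
\[
D=\sum_{\gamma\in\Gamma}(\beta\cdot\gamma)^2D_\gamma.
\]
The $\tau$-disc covers a branch $b$ with degree $e/e_b$, and $D$ vanishes on it to order $\sum d_n^2$. Hence
\begin{equation}\label{Db}
D\cdot[b]=e_bw(b).
\end{equation}

\begin{lem}\label{split}
If $\gamma\in\Gamma$ and $\gamma'=\beta-\gamma$, then $D_\gamma\cdot[\M]^{vir}=(\gamma\cdot\gamma')N_0(\gamma)N_1(\gamma')$.
\end{lem}

\begin{proof}
By the splitting axiom, the left side is the intersection number in the fourfold $\cX$ of the two dimensional cycles
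\[
Z_\gamma=\ev_*[\Mb_{0,1}(\cX/B,\gamma)]^{vir},\qquad
Z_{\gamma'}=\ev_{2*}\big(\ev_1^*[x]\cap[\Mb_{1,2}(\cX/B,\gamma')]^{vir}\big),
\]
where $[x]$ is the class of the section. The first is supported on $\cX|_{B_\gamma}$, which is topologically $X\times B_\gamma$. Its Borel-Moore class there has the form $\alpha\times[B_\gamma]$ with $\alpha\in H_2(X,\mathbf Q)$. We find $\alpha$ by restricting to a disc transverse to $B_\gamma$. By (R) and the divisor axiom, $\alpha=N_0(\gamma)\gamma$. In the same way $Z_{\gamma'}$ has class $N_1(\gamma')\gamma'\times[B_{\gamma'}]$. The lemma follows, since $B_\gamma$ and $B_{\gamma'}$ meet transversely in one point.
\end{proof}

We know nothing about the cycle $Z$ in (\ref{vir}), not even its sign. The coefficients of $D$ were chosen so that this does not matter.

\begin{lem}\label{vert}
$D$ has degree zero on every complete curve in $\M_0$.
\end{lem}

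\begin{proof}
Let $f:\cC\to X$ be a family in $\M_0$ over a smooth complete connected curve $V$, with marked section $p$. By Lemma \ref{core}, after a finite base change $\cC$ contains $E\times V$, on which $f$, $p$ and the attaching points are constant.

On the universal curve over the Artin stack, the genus zero parts split off over $D_\gamma$ form a Cartier divisor $F_\gamma$. On $\cC$ put
\[
L=f^*\cO_X(\beta)\otimes\cO(-\beta^2p),\qquad L_0=L\otimes\cO\Big(\sum_\gamma(\beta\cdot\gamma)F_\gamma\Big).
\]
In a fibre, a node $n$ contributes $d_n$ to the degree of the twist on the adjacent component nearer to $E$, and $-d_n$ on the other adjacent component. So $L_0$ has degree zero on every component of every fibre.

A line bundle of degree $c$ on the fibres of $F_\gamma$ has intersection number $c\deg_VD_\gamma$ with $F_\gamma$. This is the projection formula on the smooth stack of labelled curves with a line bundle, pulled back to $V$. We have $c=0$ for $L_0$ and $c=\beta\cdot\gamma$ for $L$. Therefore
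\[
L_0^2=L_0\cdot L=L^2+\deg_VD.
\]

Now $L^2=0$, because $f(\cC)$ is a curve, $f(p)$ is a point, and $p$ is a constant section of $E\times V$. On a component of $\cC$ with rational fibres, $L_0$ is numerically a multiple of the fibre, and has square zero. The restriction of $L_0$ to a fibre of $E\times V\to V$ is
\[
f^*\cO_X(\beta)\otimes\cO_E\Big(-\beta^2p+\sum_{n\in E}d_n\,n\Big),
\]
which has degree zero and does not depend on the fibre. So $L_0$ has square zero on $E\times V$ as well. Thus $L_0^2=0$ and $\deg_VD=0$.
\end{proof}

Intersect (\ref{vir}) with $D$. By (\ref{Db}) and the two lemmas, we obtain Proposition \ref{total}.

For example, let $X$ be a very general quartic containing a line, and let $\beta$ be the hyperplane class. Then $m=1$. The only nonzero term has $\gamma$ the line and $\gamma'$ the residual cubic, and it equals $3$. The plane through $x$ and the line gives three stable maps, so (\ref{main}) is an equality in this case.

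\section{Calculation of $n_g(A)$, Part I}

Let $\Lambda=H^2(Y,\bZ)$, and let $P\subset\Lambda\otimes\bR$ be the positive $3$-plane of self-dual harmonic classes. Write $\gamma=\gamma^++\gamma^-$ with $\gamma^+\in P$ and $\gamma^-\in P^\perp$, so that $\gamma^2=|\gamma^+|^2-|\gamma^-|^2$. In the Euclidean norm $(|\gamma^+|^2+|\gamma^-|^2)^{1/2}$, the lattice $\Lambda$ has covolume one. ``Almost every metric'' refers to the Lebesgue measure class on the space of planes $P$.

The twistor sphere is the unit sphere $S^2\subset P$, and the complex structure $\xi\in S^2$ has K\"ahler class $\sqrt{2\vol(Y)}\,\xi$. A class $\beta$ can be effective only for $\xi=\beta^+/|\beta^+|$. We call this complex surface $X_\beta$. Then
\[
\Pic X_\beta=\{\gamma\in\Lambda:\gamma^+\in\bR\beta^+\}.
\]
Put $\lambda=2\sqrt2\,\pi$. A curve of class $\beta$ has area $\sqrt{2\vol(Y)}\,|\beta^+|$. So if the given points are general in every $X_\beta$,
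\begin{equation}\label{count}
n_g(A)=\sum_{\substack{\beta\text{ primitive}\\0<|\beta^+|\le R}}S_g(X_\beta,\beta),\qquad\lambda R=T.
\end{equation}

The sequence $a_g(n)$ is nondecreasing. By modularity, its generating series at $q=e^{-z}$ is asymptotic to $(\pi^2/3z^3)^g(z/2\pi)^{12}e^{4\pi^2/z}$ as $z\to0$ in any closed sector of the right half plane. Ingham's Tauberian theorem \cite{I} gives
\begin{equation}\label{ingham}
a_g(n)\sim2^{-1/2}(24\pi)^{-g}\,n^{3g/2-27/4}e^{4\pi\sqrt n}.
\end{equation}
For $k=|\gamma^+|\ge1$ and $y=|\gamma^-|$, define
\[
W_g(\gamma)=k^{3g-27/2}\exp\big(\lambda k-y^2/k\big).
\]

\begin{lem}\label{bound}
We have $a_g(\frac12\gamma^2)\ll W_g(\gamma)$. Suppose that $g\le1$, that $\gamma$ is effective, and that the primitive class $\gamma_0$ on the ray of $\gamma$ has $|\gamma_0^+|\ge1$. Then $N_g(\gamma)\ll W_g(\gamma)$, and $N_g(\gamma)=0$ unless $y^2\le3k^2$. The constants depend only on $g$.
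\end{lem}

\begin{proof}
For $y\le k$ we have $4\pi\sqrt{\gamma^2/2}=\lambda\sqrt{k^2-y^2}\le\lambda k-4y^2/k$. If $y\le k/2$, the first bound follows from (\ref{ingham}). If $k/2<y\le k$, the spare factor $e^{-3y^2/k}$ absorbs any power of $k$. The divisibility of $\gamma$ in the second statement is at most $k$. So the terms $j\ge2$ of (\ref{mcf}) add up to at most $e^{\lambda k/2}$ times a power of $k$, which is $\ll W_g(\gamma)$.

If $y>k$, the numbers vanish unless $\gamma$ is a multiple of a $(-2)$-class. In that case they are at most $1$, and $y^2\le3k^2$, so that $W_g(\gamma)\gg1$.
\end{proof}

We count lattice points by packing balls. Let $s\ge1$. The number of $\gamma\in\Lambda$ with $s\le|\gamma^+|\le s+1$ and $|\gamma^-|\le y$ is $\ll s^2(1+y)^{19}$. Hence
\begin{equation}\label{shell}
\sum_{s\le|\gamma^+|\le s+1}W_g(\gamma)\ll s^{3g-2}e^{\lambda s}.
\end{equation}
Next let $H\subset\bR\xi\oplus P^\perp$ be a subspace of dimension at most $\rho$, containing a nonzero vector with $|\gamma^-|\le2|\gamma^+|$. The condition $s\le\gamma\cdot\xi\le s+1$ cuts out a slab of bounded width in $H$. So the count in this slab is $\ll(1+y)^{\rho-1}$, and
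\begin{equation}\label{slab}
\sum_{\gamma\in H,\ s\le\gamma\cdot\xi\le s+1}W_g(\gamma)\ll s^{3g-14+\rho/2}e^{\lambda s}.
\end{equation}
These constants depend only on $g$ and on a lower bound for the norms of nonzero lattice vectors.

\begin{proof}[Proof of (\ref{unif})]
Here we use the notation above for the lattice $\Pic X$, with $\gamma^+$ the projection to $\bR\beta$. Put $r=\sqrt{\beta^2}$. If $m<r$, the lower bound is trivial for large $C_0$, so assume $m\ge r$. Every nonzero effective class then has $|\gamma^+|\ge1$. A nonzero class either is effective up to sign or has negative square, so it has Euclidean norm at least $1$. All constants below are therefore absolute.

For a nonzero term of (\ref{main}), put $k=|\gamma^+|$ and $k'=|\gamma'^+|=r-k$. Then $\beta\cdot\gamma=kr$, $|\gamma\cdot\gamma'|\le4kk'$ and $\gamma'^-=-\gamma^-$. For $k$ in a unit interval, the sum of $\exp(-y^2/k-y^2/k')$ over $\gamma$ is $\ll\min(k,k')^{19/2}$. Also $N_1(\beta)\gg r^{-21/2}e^{\lambda r}$. By Lemma \ref{bound},
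\[
1-\frac{S_1(X,\beta)}{N_1(\beta)}\ll\frac{r^{25/2}}{m^2}\sum k^{-21/2}k'^{-19/2}\min(k,k')^{19/2}\ll\frac{r^3\log r}{m^2},
\]
where the sum has one term for each unit interval in $1\le k\le r-1$. This completes the proof of Theorem \ref{thmA}.
\end{proof}

From now on the metric is fixed, and constants may depend on it.

\begin{prop}\label{lattice}
For every metric and every continuous function $\varphi$ on $S^2$, with mean value $\bar\varphi$,
\[
\sum_{\substack{\beta\text{ primitive}\\0<|\beta^+|\le R}}\varphi\big(\beta^+/|\beta^+|\big)\,a_g(\tfrac12\beta^2)=(\bar\varphi+o(1))\,\Phi_g(\lambda R).
\]
\end{prop}

\begin{proof}
Give $\beta$ the coordinates
\[
(\xi,s,z)=\big(\beta^+/|\beta^+|,\ |\beta^+|-R,\ \beta^-/\sqrt R\big)\in S^2\times\bR\times P^\perp.
\]
We first show that $R^{-23/2}$ times the counting measure of $\Lambda$ converges on compact sets to $d\xi\,ds\,dz$, where $d\xi$ has mass $4\pi$.

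Take a test function $F=\varphi_1(\xi)\varphi_2(s)\varphi_3(z)$, with each factor smooth and compactly supported. Its Fourier transform on $\Lambda\otimes\bR$ satisfies, for every $N$,
\[
|\hat F(\eta)|\ll R^{23/2}(1+R|\eta^+|)^{-1}(1+|\eta^+|)^{-N}(1+\sqrt R\,|\eta^-|)^{-N}.
\]
Here the factor $(1+R|\eta^+|)^{-1}$ is the stationary phase bound on spheres of radius about $R$ in $P$. The other two come from integration by parts. A nonzero vector of the dual lattice has $|\eta^+|$ or $|\eta^-|$ bounded below. Poisson summation therefore gives $\sum_\Lambda F=\int F+O(R^{21/2})$, as required.

The same holds for $j\Lambda$, with density $j^{-22}$. Over a fixed compact set, $j\Lambda$ has $\ll(1+R/j)^2(1+\sqrt R/j)^{19}$ points, and it has none unless $j\ll R$. The sum of these bounds over $j>J$ is $\ll R^{23/2}J^{-20}+R^{3/2}$. By M\"obius inversion, the primitive vectors have limit measure $\zeta(22)^{-1}d\xi\,ds\,dz$.

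By (\ref{ingham}), uniformly on compact sets,
\[
a_g(\tfrac12\beta^2)\sim2^{-1/2}(24\pi)^{-g}(R/\sqrt2)^{3g-27/2}e^{\lambda R}\cdot e^{\lambda s-\lambda|z|^2/2}.
\]
By Lemma \ref{bound} and the packing bound, the regions $s<-M$ and $|z|>M$ contribute at most $\varepsilon(M)R^{3g-2}e^{\lambda R}$, where $\varepsilon(M)\to0$ as $M\to\infty$. The integral of $e^{\lambda s-\lambda|z|^2/2}$ over $S^2\times(-\infty,0]\times P^\perp$ is $\sqrt2\cdot2^{-19/4}$. So the sum is $\bar\varphi+o(1)$ times
\[
\frac4{\zeta(22)}\,(24\pi)^{-g}(R/\sqrt2)^{3g}R^{-2}e^{\lambda R}=\Phi_g(\lambda R).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
The upper bound follows from (\ref{count}), Lemma \ref{upper} and Proposition \ref{lattice}.

Fix a primitive $\beta$ with $\beta^2>0$. The period of $X_\beta$ is the oriented plane $P\cap\beta^\perp$. The map $P\mapsto P\cap\beta^\perp$ is equivariant for the real stabilizer of $\beta$, which acts transitively on the period domain. It is therefore a submersion. Hence for almost every $P$, all the pairs $(X_\beta,\beta)$ are very general, and equality holds in Lemma \ref{upper}. The classes with $\beta^2\le0$ contribute only $O(R^{22})$.
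\end{proof}

\section{Calculation of $n_g(A)$, Part II}

We now prove Theorem \ref{thmB}. The last argument fails for special metrics. For instance, if $P$ is defined over $\mathbf Q$, then every $X_\beta$ has Picard number $20$, and a positive proportion of the systems $|\beta|$ have reducible members.

Let $\Lambda^+\subset P$ be the image of $\Lambda$. It is a free abelian group of some rank $h$, with $3\le h\le22$. Put
\[
\theta=\frac7{4h},\qquad
\rho=\begin{cases}20&h=3,\\19&h=4,\\18&h\ge5.\end{cases}
\]
In each case
\begin{equation}\label{expo}
2\theta>\tfrac12(\rho-18).
\end{equation}

\begin{lem}\label{plane}
There is a $2$-plane $P_0\subset P$ such that $X_\beta$ has Picard number at most $\rho$ whenever $\beta^+\notin P_0$.
\end{lem}

\begin{proof}
Consider the lines in $P$ that meet $\Lambda^+$ in a group of rank greater than $h/3$. No three of them are linearly independent, so they all lie in some plane $P_0$. For $\beta^+\notin P_0$, the Picard number is at most $(22-h)+h/3$. The integer part of this number is at most $\rho$.
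\end{proof}

Let $\beta$ be primitive, and suppose that $r=|\beta^+|$ satisfies $r^\theta\ge2$. We say that $\beta$ is \emph{good} if

1) $|\beta^-|\le r/2$;

2) $\beta^+\notin P_0$; and

3) the class $\gamma$ of every integral curve on $X_\beta$ has $|\gamma^+|\ge r^\theta$.

\begin{lem}\label{bad}
For large $s$, the sum of $a_1(\frac12\beta^2)$ over the primitive classes with $s\le r\le s+1$ that are not good is $\ll s^{3/4}e^{\lambda s}$.
\end{lem}

\begin{proof}
We bound the sum of $W_1(\beta)$. The classes violating 1) contribute an exponentially small fraction of $e^{\lambda s}$. For those violating 2), the factor $s^2$ in the packing bound becomes $s$, so they contribute $\ll e^{\lambda s}$.

If $\gamma$ violates 3), then $\gamma^2\ge-2$, so $\gamma$ has Euclidean norm $\ll s^\theta$. The quotient $\Lambda/(\Lambda\cap P^\perp)$ is a lattice of rank $h$ for the quotient norm. Hence $\gamma^+$ takes $\ll s^{h\theta}=s^{7/4}$ values. Each value determines the ray of $\beta^+$. By (\ref{slab}) in dimension $20$, each ray contributes $\ll s^{-1}e^{\lambda s}$.
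\end{proof}

\begin{prop}\label{good}
The sum of $a_1(\frac12\beta^2)-S_1(X_\beta,\beta)$ over the good classes with $s\le r\le s+1$ is $o(se^{\lambda s})$.
\end{prop}

\begin{proof}
Let $\beta$ be good. If $\gamma$ is the class of an integral curve on $X_\beta$ and $k=|\gamma^+|$, then $|\gamma^-|^2\le k^2+2\le\frac32k^2$. By 1), $\beta\cdot\gamma\ge kr/3$. Since $\beta^2>0$, the surface $X_\beta$ is projective, $\beta$ is ample, and
\[
m\ge r^{1+\theta}/3.
\]

Take a nonzero term of (\ref{main}), and put $k=|\gamma^+|$ and $k'=|\gamma'^+|$. Then $k+k'=r$. By (\ref{mcf}), the primitive classes on the rays of $\gamma$ and $\gamma'$ have square at least $-2$, so they are effective. By 3), Lemma \ref{bound} applies to $\gamma$ and $\gamma'$. It gives $|\beta\cdot\gamma|\le2kr$ and $|\gamma\cdot\gamma'|\le4kk'$. Theorem \ref{thmA} now yields
\[
a_1(\tfrac12\beta^2)-S_1(X_\beta,\beta)\ll s^{-2\theta}\sum_{\gamma+\gamma'=\beta}k^3k'\,W_0(\gamma)W_1(\gamma'),
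\]
where the sum is over the nonzero terms.

We add this over $\beta$ by choosing $\gamma$ first. Let $i\le k<i+1$ for an integer $i\ge1$, and put $i'=\max(1,s-i)$. The class $\gamma$ determines $X_\beta$. So $\gamma'$ lies in the span of $\Pic X_\beta$, a space of dimension at most $\rho$ which contains $\gamma$. Moreover $k'$ lies within distance $1$ of $s-i$. By (\ref{slab}),
\[
\sum_{\gamma'}k'W_1(\gamma')\ll i'^{\,\rho/2-10}e^{\lambda(s-i)}.
\]
By (\ref{shell}), the sum of $k^3W_0(\gamma)$ over these $\gamma$ is $\ll ie^{\lambda i}$. The total is therefore
\[
\ll s^{-2\theta}e^{\lambda s}\sum_{1\le i\le s}i\cdot i'^{\,\rho/2-10}\ll s^{1-2\theta+(\rho-18)/2}(\log s)\,e^{\lambda s}.
\]
By (\ref{expo}) this is $o(se^{\lambda s})$.
\end{proof}

By Lemma \ref{upper}, $0\le S_1(X_\beta,\beta)\le a_1(\frac12\beta^2)$ for every primitive $\beta$. Add the estimates of Lemma \ref{bad} and Proposition \ref{good} over $s\le R$. We obtain
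\[
\sum_{\substack{\beta\text{ primitive}\\0<|\beta^+|\le R}}\big|a_1(\tfrac12\beta^2)-S_1(X_\beta,\beta)\big|=o(Re^{\lambda R}).
\]
So Proposition \ref{lattice} holds with $S_1(X_\beta,\beta)$ in place of $a_1(\frac12\beta^2)$. The point has only to avoid a proper analytic subset of each of the countably many surfaces $X_\beta$. Since
\[
\Phi_1(T)=\frac{Te^T}{48\pi^2\zeta(22)},
\]
both assertions of Theorem \ref{thmB} follow from (\ref{count}).

\end{document}
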